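# Convex lattice polytopes: entropy in every dimension and the limit shape in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large deviation principle for convex lattice polytopes in every dimension. The entropy of a shape is a constant multiple of its affine surface area. This gives the logarithmic asymptotics of the number of lattice polytopes in a large dilate of any convex body. We also prove that every convex body in $\mathbb R^3$ has a unique convex subset of maximal affine surface area. Hence random lattice polytopes in any three-dimensional convex body have a limit shape. In every dimension, a smooth body of positive affine mean curvature is its own limit shape. These limit shapes are the same for all bounded local weights.

## 1. Introduction

Fix $d\ge2$ and put
$$m=d-1,\qquad \beta=\frac{d-1}{d+1},\qquad \alpha=d\beta .$$
A *lattice polytope* is the convex hull of a nonempty finite subset of $\mathbb Z^d$. Let $\mathcal K$ be the space of nonempty compact convex subsets of $\mathbb R^d$, with the Hausdorff metric. A *convex body* is an element of $\mathcal K$ with interior points. Its *affine surface area* is
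$$\operatorname{as}(L)=\int_{\partial L}\kappa^{1/(d+1)}\,d\mathcal H^{m},$$
where $\kappa$ is the Gauss curvature, defined almost everywhere. We put $\operatorname{as}(L)=0$ if $L$ has no interior. This functional is upper semicontinuous [18]. So for a convex body $K$ the maximum
$$A(K)=\max\{\operatorname{as}(L):L\in\mathcal K,\ L\subset K\}$$
is attained on a nonempty compact set $\mathcal M(K)\subset\mathcal K$.

### Previous results

Vershik [25], Bárány [2] and Sinai [24] found the limit shape of convex lattice polygonal lines. For planar $K$, Bárány [3] proved that $\mathcal M(K)$ is a single body, that this body is the limit shape of the lattice polygons in $tK$, and that the logarithm of their number is asymptotic to a constant times $A(K)t^{2/3}$. Vershik and Zeitouni [26] proved the planar large deviation principle. Bárány and Prodromou [7] treated polygons with the most vertices.

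Vershik and Prokhorov conjectured that the limit shape is universal, that is, unchanged within broad classes of weights. Planar results of this kind are due to Bogachev and Zarbaliev [11], Bogachev [10], and Bureaux and Enriquez [12].

All this work uses the encoding of a convex polygon by its edge vectors. In higher dimensions that encoding handles zonotopes [5, 9]. For general lattice polytopes with $d\ge3$, only orders of magnitude were known: both the logarithm of their number in $tK$ and their largest number of vertices are of order $t^\alpha$ [1, 6, 8].

Uniqueness of the maximizer was also open for $d\ge3$; see [4, 15], and [23] for regularity. Bárány [4] names it as an obstacle to a higher-dimensional theory. It is known that $\mathcal M(K)=\{K\}$ when $K$ is of elliptic type [22]. For smooth $K$, this condition means that all affine principal curvatures are nonnegative.

### New results

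The *star* of a vertex $v$ of a polytope $P$ is
$$\operatorname{st}(v,P)=\{v'-v:[v,v']\text{ is an edge of }P\}.$$
A *local weight* is a $GL_d(\mathbb Z)$-invariant function $w$ on finite subsets of $\mathbb Z^d$ such that $e^{-b}\le w\le e^b$ for some $b$. Put
$$w(P)=\prod_v w(\operatorname{st}(v,P)),\qquad N_t(\mathcal A)=\sum_{P:\ P/t\in\mathcal A}w(P),$$
where $P$ runs over lattice polytopes. The choice $w\equiv1$ is ordinary counting. Other choices reward or penalize vertices according to their degrees, their tangent cones, or the lattice lengths of their edges.

**Theorem 1.** *For every $d\ge2$ and every local weight $w$ there is a constant $c=c(d,w)\in(0,\infty)$ with the following properties as $t\to\infty$.*

*(a) For compact $\mathcal A\subset\mathcal K$ and open $\mathcal G\subset\mathcal K$,*
$$\limsup t^{-\alpha}\log N_t(\mathcal A)\le c\sup_{\mathcal A}\operatorname{as},\qquad \liminf t^{-\alpha}\log N_t(\mathcal G)\ge c\sup_{\mathcal G}\operatorname{as}.$$

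*(b) For every convex body $K$,*
$$\log\sum_{P\subset tK}w(P)\sim c\,A(K)\,t^{d(d-1)/(d+1)}.$$

*(c) Choose a lattice polytope $P_t\subset tK$ with probability proportional to its weight. For each $\zeta>0$ there is $c'>0$ such that, for large $t$,*
$$\mathbb P\{\operatorname{dist}(P_t/t,\mathcal M(K))\ge\zeta\}\le e^{-c't^\alpha}.$$

**Theorem 2.** *For every convex body $K\subset\mathbb R^3$, the set $\mathcal M(K)$ consists of a single body $K_0$. Consequently $P_t/t\to K_0$ in probability, for every local weight.*

**Theorem 3.** *Let $K\subset\mathbb R^d$ be a smooth convex body of positive Gauss curvature, with affine mean curvature $H$. Then $K\in\mathcal M(K)$ if and only if $H\ge0$. If $H>0$, then $\mathcal M(K)=\{K\}$, so $P_t/t\to K$ in probability for every local weight.*

**Corollary 4.** *There is $a_d>0$ such that, for every convex body $K\subset\mathbb R^d$, the largest number of vertices of a lattice polytope in $tK$ is asymptotic to $a_dA(K)t^\alpha$. The polytopes $P$ attaining this number satisfy $\operatorname{dist}(P/t,\mathcal M(K))\to0$.*

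We do not evaluate $c$ or $a_d$ for $d\ge3$. For general $K$ and $d\ge4$, we do not decide whether $\mathcal M(K)$ is a single body. The unbounded planar weights of [11] are not local weights in our sense.

### Method

We define $c$ as the best entropy that a patch of paraboloid achieves, for any lattice and along any sequence of scales. A covering argument then gives the upper bound.

For the lower bound, equidistribution in the space of lattices lets us cover a fixed fraction of any much larger patch by lattice-equivalent copies of a nearly optimal one. Using many scales, we cover almost all of it.

Homogeneous dynamics was applied to lattice points near a parabola in [14]. Approximation by quadratic patches appears in the large deviation theory of hives [20].

## 2. Tools

We write points of $\mathbb R^d$ as $(x,y)\in\mathbb R^m\times\mathbb R$, and $|E|$ for the Lebesgue measure of a set $E$. Let $B$ be the closed unit ball of $\mathbb R^m$, and let $q(x)=|x|^2/2$. All affine maps are invertible. We put $[T]=|\det T|^\beta$, so that $[tT]=t^\alpha[T]$ and $\operatorname{as}(TL)=[T]\operatorname{as}(L)$.

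The *lower function* of $L$ is $f_L(x)=\min\{y:(x,y)\in L\}$. By Alexandrov's theorem it has a second-order Taylor expansion almost everywhere. The affine area element on its graph is $(\det D^2f_L)^{1/(d+1)}dx$.

We use three classical estimates, with constants depending only on $d$.

* A lattice polytope of volume $V>0$ has at most $CV^\beta$ vertices (Andrews [1]).
* Up to affine automorphisms of $\mathbb Z^d$, there are at most $\exp(CV^\beta)$ full-dimensional lattice polytopes of volume at most $V$ (Bárány and Vershik [8]).
* For large $t$, the convex hull of the lattice points in the ball of radius $t$ about $0$ has at least $t^\alpha/C$ vertices (Bárány and Larman [6]).

**Lemma 5.** *There is $C_0=C_0(d)$ with the following property. Let $D$ be a nonempty bounded open convex set, and let $t$ be large in terms of $D$. Then $tD\cap\mathbb Z^d$ has at most $\exp(C_0|D|^\beta t^\alpha)$ subsets in convex position, and each has at most $C_0|D|^\beta t^\alpha$ points.*

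*Proof.* For large $t$, the set $tD\cap\mathbb Z^d$ affinely spans $\mathbb R^d$. Any subset in convex position therefore extends to a full-dimensional one by adding at most $d+1$ points, each outside the current affine hull. An affine map is determined by the images of $d+1$ independent points, so each equivalence class has only polynomially many members in $tD$. Now apply the first two estimates. ∎

Let $X=SL_d(\mathbb R)/SL_d(\mathbb Z)$ be the space of lattices of covolume one, with invariant probability measure $\mu$. Put
$$u_a(x,y)=(x,\,y-a\cdot x),\qquad g_\rho(x,y)=(\rho^{1/d}x,\,\rho^{-m/d}y).$$
Then $g_\rho u_{a+\rho a'}=u_{a'}g_\rho u_a$. We use two standard facts. First, the group $\{u_a:a\in\mathbb R^m\}$ acts ergodically on $(X,\mu)$ (Moore [19]). Second, expanding horospheres equidistribute (see [17, §1]): for every $\Lambda\in X$ and every open $\mathcal V\subset X$,
$$\liminf_{\rho\to0}\,|\{a\in B:g_\rho u_a\Lambda\in\mathcal V\}|\ge\mu(\mathcal V)|B|. \tag{1}$$

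## 3. Covering a convex surface

Put $Y=B\times[-3,3]$ and $Y_\delta=\{|x|<1-2\delta,\ |y|<3\}$. Call a convex body $M$ *$\delta$-parabolic* if
$$2B\times\{3\}\subset\operatorname{int}M\qquad\text{and}\qquad \max_{2B}|f_M-q|<\delta^2/4 .$$
This is an open condition on $M$.

**Lemma 6.** *Let $L$ be a convex body and $\eta>0$. For every sufficiently small $\delta>0$ there are finitely many affine maps $T_i$ and bounded open convex sets $D_j$ such that:*

1. *each $T_i^{-1}L$ is $\delta$-parabolic, and the cylinders $T_iY$ are disjoint and have diameter less than $\eta$;*
2. *the sets $T_iY_\delta$ and $D_j$ cover $\partial L$;*
3. *$\big||B|\sum_i[T_i]-\operatorname{as}(L)\big|<\eta$ and $\sum_j|D_j|^\beta<\eta$.*

*Proof.* Fix a fine cubical grid whose hyperplanes meet $\partial L$ in a null set. In each closed cell, and in suitable orthonormal coordinates, $\partial L$ is part of the graph of $f=f_L$ over a compact subset of the interior of its domain. The implied constants below depend only on $L$ and these charts.

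*Step 1. A compact set $E\subset\partial L$ with $\mathcal H^m(E)=O(\delta)$ has a finite cover by bounded open convex sets $D$ with $\sum|D|^\beta=O(\delta^{1-\beta})$.*

Work in one chart, and extend $f$ from a neighbourhood of its compact base to a Lipschitz convex function on $\mathbb R^m$. Cover the base by $O(h^{-m})$ grid cubes of side $h$. For the cube with centre $a$, put
$$\Delta(a)=\sum_{k=1}^m\big(f(a+mhe_k)+f(a-mhe_k)-2f(a)\big).$$
This cube lies in the convex hull of the points $a\pm mhe_k$. So on the cube, $f$ exceeds a supporting affine function at $a$ by at most $\Delta(a)$. The graph over the cube therefore lies in an open convex set of volume at most $2h^m(\Delta(a)+h^2)$.

The second differences are nonnegative and telescope to $O(h)$ along each grid line. Hence $\sum_a\Delta(a)=O(h^{2-m})$, and the volumes sum to $O(h^2)$.

Suppose $n$ of the cubes meet the projection of the part of $E$ in this cell. By compactness, $nh^m=O(\delta)$ for small $h$. Since $2\beta=m(1-\beta)$, Hölder's inequality for these $n$ sets gives
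$$\sum|D|^\beta\le n^{1-\beta}O(h^{2\beta})=O(\delta^{1-\beta}).$$

*Step 2.* Let $\Omega\subset\mathbb R^m$ be the projection of the part of $\partial L$ in one open cell. Put $g=(\det D^2f)^{1/(d+1)}$, which is integrable on $\Omega$. Almost every $a\in\Omega$ is both a point of second-order differentiability of $f$ and a Lebesgue point of $g$.

At such a point, put $U=D^2f(a)$ if $g(a)>0$. If $g(a)=0$, choose a positive definite $U\ge D^2f(a)$ with $(\det U)^{1/(d+1)}\le\delta$. Put $Q=U^{-1/2}$ and
$$T(x,y)=\big(a+\rho Qx,\ f(a)+\rho\nabla f(a)\cdot Qx+\rho^2y\big),\qquad E_{a,\rho}=a+\rho QB .$$
Direct calculation gives $|B|\,[T]=(\det U)^{1/(d+1)}|E_{a,\rho}|$. For all small $\rho$, the following hold:

* $TY$ lies in the cell and has diameter less than $\eta$;
* the mean of $g$ on $E_{a,\rho}$ is within $\delta$ of $g(a)$;
* if $g(a)>0$, then $T^{-1}L$ is $\delta$-parabolic;
* if $g(a)=0$, then $D=\operatorname{int}TY$ contains the graph over $\operatorname{int}E_{a,\rho}$, and $|D|^\beta=O(\delta|E_{a,\rho}|)$.

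Apply Vitali's covering theorem, in the form that allows the eccentricity to depend on the point [21, Ch. IV, §3]. It gives finitely many disjoint ellipsoids of this kind covering $\Omega$ up to measure $\delta$. Do this in every cell.

The ellipsoids with $g(a)>0$ supply the maps $T_i$, and $|B|\sum[T_i]\to\operatorname{as}(L)$ as $\delta\to0$. The others supply sets $D_j$ with $\sum|D_j|^\beta=O(\delta)$. The part of $\partial L$ not covered by these $D_j$ and the $T_iY_\delta$ is compact and has measure $O(\delta)$. Cover it by Step 1. ∎

## 4. The local entropy and the upper bound

An *element* is a point $v=(x,y)$ together with a half-space
$$\{(x',y'):y'\ge\ell(x')\},\qquad \ell(x')=y+p\cdot(x'-x).$$
For $0<\varepsilon<1/100$, it is an *$\varepsilon$-element* if
$$|x|<1,\qquad |y-q(x)|<\varepsilon,\qquad |p-x|<\varepsilon .$$

A finite set $S$ is *$\varepsilon$-admissible* if at each $v\in S$ there is an $\varepsilon$-element whose half-space contains $S\setminus\{v\}$ in its interior. Such a set is in convex position. A point $v\in S$ is *sealed* if every supporting half-space of $\operatorname{conv}S$ at $v$ gives an $\varepsilon$-element.

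For an affine map $T$, let $Z_\varepsilon(T)$ be the total weight of the sets $S\subset\mathbb Z^d$ for which $T^{-1}S$ is $\varepsilon$-admissible. Here the weight of $S$ is a product over $v\in S$. The factor is $w(\operatorname{st}(v,\operatorname{conv}S))$ if $T^{-1}v$ is sealed, and $e^{-b}$ otherwise.

The empty set contributes $1$, and $Z_\varepsilon(T)$ is nondecreasing in $\varepsilon$. Also,
$$Z_\varepsilon(\phi T)=Z_\varepsilon(T)\quad\text{for every affine automorphism }\phi\text{ of }\mathbb Z^d. \tag{2}$$
Define
$$\gamma(\varepsilon)=\sup_T\ \limsup_{t\to\infty}\frac{\log Z_\varepsilon(tT)}{[tT]},\qquad \gamma=\lim_{\varepsilon\downarrow0}\gamma(\varepsilon),\qquad c=\frac{\gamma}{|B|}.$$
Lemma 5, applied to $D=\operatorname{int}TY$, gives $0\le\gamma\le\gamma(\varepsilon)<\infty$.

**Lemma 7.** *Let $P$ be a $\delta$-parabolic polytope with $\delta\le\varepsilon$, and let $S$ be the set of its vertices in $\operatorname{int}Y$. Then $S$ is $\varepsilon$-admissible. Every $v\in S\cap Y_\delta$ is sealed and has the same star in $\operatorname{conv}S$ as in $P$.*

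*Proof.* Let $p$ be a subgradient of $f_P$ at $x\in B$. For every unit vector $e$,
$$\delta(p-x)\cdot e\le f_P(x+\delta e)-f_P(x)-\delta x\cdot e<\delta^2 .$$
Hence $|p-x|<\delta$.

A vertex $v=(x,y)\in S$ lies directly below the interior point $(x,3)$. So $y=f_P(x)$, and all supporting half-spaces of $P$ at $v$ come from subgradients. They are therefore $\varepsilon$-elements, and one of them exposes $v$. This proves admissibility.

An edge at $v$ lies in one of these supporting hyperplanes. The slope of that hyperplane is a subgradient at $x'$ for every point $(x',y')$ of the edge. Thus $|x'-x|<2\delta$ as long as $|x'|\le1$. If $v\in Y_\delta$, the edge cannot reach $|x'|=1$, so its other endpoint is in $S$. Hence $P$ and $\operatorname{conv}S$ have the same tangent cone and the same edges at $v$. ∎

**Proposition 8.** *For $L\in\mathcal K$ and $\theta>0$, there is a neighbourhood $\mathcal N$ of $L$ such that*
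$$\limsup t^{-\alpha}\log N_t(\mathcal N)\le c\operatorname{as}(L)+\theta .$$

*Proof.* If $L$ has no interior, it lies in an open convex set of arbitrarily small volume, and Lemma 5 applies.

Otherwise apply Lemma 6 with $\delta\le\varepsilon$. Choose $\mathcal N$ so that, for all $M\in\mathcal N$, each $T_i^{-1}M$ is $\delta$-parabolic and the same open sets cover $\partial M$.

Let $P/t\in\mathcal N$. Let $S_i$ and $R_j$ be the sets of vertices of $P$ in $\operatorname{int}(tT_iY)$ and in $tD_j$, respectively. These sets determine $P$. By Lemma 7, $S_i$ is counted by $Z_\varepsilon(tT_i)$, and every vertex outside $\bigcup R_j$ receives its true factor in exactly one $S_i$. So $w(P)$ is at most $\exp(2b\sum_j\#R_j)$ times the product of the weights of the $S_i$. Lemma 5 now gives
$$\limsup t^{-\alpha}\log N_t(\mathcal N)\le\gamma(\varepsilon)\,\frac{\operatorname{as}(L)+\eta}{|B|}+(1+2b)C_0\eta .$$
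Take $\varepsilon$ and $\eta$ small. ∎

## 5. Every paraboloid patch attains the optimal entropy

**Proposition 9.** *For every affine map $T$ and every $\varepsilon_0\in(0,1/100)$,*
$$\liminf_{t\to\infty}\frac{\log Z_{\varepsilon_0}(tT)}{[tT]}\ge\gamma .$$

The proof combines a gluing inequality with a packing lemma.

### Gluing

Call an element *insulated* if
$$|x|<1-4\sqrt\varepsilon,\qquad \varepsilon<y-q(x)<3\varepsilon,\qquad |p-x|<\varepsilon .$$
For such an element,
$$\ell(x')<q(x')-\varepsilon\quad\text{whenever }|x'|\ge1. \tag{3}$$
Indeed, $r=|x'-x|$ exceeds $4\sqrt\varepsilon$, and so $q(x')-\ell(x')>r^2/2-\varepsilon r-3\varepsilon>\varepsilon$.

Put
$$\lambda=1-5\sqrt\varepsilon,\qquad \sigma(x,y)=(\lambda x,\ \lambda^2y+2\varepsilon).$$
The map $\sigma$ sends the $\varepsilon$-elements into a compact subset of the open set of insulated elements. So there is a neighbourhood $O$ of the identity in the affine group such that, for each $h\in O$, the map $h\sigma$ sends all $\varepsilon$-elements to insulated elements.

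We shall use the following observation.

**(G)** Let $v$ be a vertex of a full-dimensional polytope. Add finitely many points that lie in the interior of every supporting half-space at $v$. Then the supporting half-spaces at $v$ do not change, nor do the faces they cut out. In particular, the star of $v$ does not change.

A set with a sealed point is full-dimensional, so (G) applies to sealed points.

The maps
$$\Pi_{a,\rho}(x,y)=\big(a+\rho x,\ q(a)+\rho a\cdot x+\rho^2y\big)$$
preserve the paraboloid $y=q(x)$. They multiply $y-q(x)$ by $\rho^2$, and $p-x$ by $\rho$.

**Lemma 10.** *Let $3\varepsilon<1/100$. If the balls $B(a_i,r_i)\subset B$ are disjoint and $h_i\in O$, then for every affine map $T$,*
$$Z_{3\varepsilon}(T)\ge\prod_i Z_\varepsilon(T\,\Pi_{a_i,r_i}h_i\sigma).$$

*Proof.* Choose a set $S_i$ counted by each factor, and view these sets in the coordinates given by $T^{-1}$. The points of $S_i$ lie above the paraboloid and over the interior of the $i$th ball. Its $\varepsilon$-elements become $3\varepsilon$-elements. By (3), their half-spaces contain all the other $S_j$ in their interiors.

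So $\bigcup S_i$ is counted by $Z_{3\varepsilon}(T)$, and it determines each $S_i$. By (G), sealed points stay sealed and keep their stars. The other points already had the least possible factor. Hence the weight of the union is at least the product of the weights. ∎

### Packing

**Lemma 11.** *Let $\Lambda\in X$, let $\mathcal U\subset X$ be nonempty and open, and let $\eta>0$. There are $J$, $R$ and $\rho_0>0$ with the following property. Whenever $\rho_0\ge\rho_1>\dots>\rho_J>0$ and $\rho_j\ge R\rho_{j+1}$ for $1\le j<J$, there are disjoint closed balls $B(a_i,r_i)\subset B$ such that*
$$r_i\in\{\rho_1,\dots,\rho_J\},\qquad g_{r_i}u_{a_i}\Lambda\in\mathcal U,\qquad \sum_i r_i^m\ge1-\eta .$$

*Proof.* Put $G_\rho=\{a\in\mathbb R^m:g_\rho u_a\Lambda\in\mathcal U\}$. Choose $\psi\in C_c(X)$ with $0\le\psi\le1_{\mathcal U}$ and $\int\psi\,d\mu=2\theta>0$. Let $\psi_n(\Lambda')$ be the mean of $\psi(u_{a'}\Lambda')$ over $|a'|\le n$.

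Fix a small $\tau>0$. By ergodicity and the mean ergodic theorem, there is $n$ such that the open set $\{\psi_n>\theta\}$ has measure greater than $1-\tau$. Apply (1) to this set, and use $g_\rho u_{a+\rho a'}=u_{a'}g_\rho u_a$. We obtain $\rho_0$ such that, for $\rho\le\rho_0$,
$$|G_\rho\cap B(a,n\rho)|>\theta\,|B(a,n\rho)| \tag{4}$$
for all $a\in B$ outside a set of measure at most $\tau|B|$. Put $R=(n+1)/\tau$, and decrease $\rho_0$ so that $\rho_0\le1/R$.

We choose balls of radius $\rho=\rho_j$ at stage $j$. Let $\Omega$ be the part of $\operatorname{int}B$ not yet covered, and put $\Omega'=\{a:\operatorname{dist}(a,\Omega^c)>\rho\}$.

The earlier balls are disjoint, and they and $B$ have radii at least $R\rho$. So the points of $\Omega$ within $(n+1)\rho$ of $\Omega^c$ have measure $O_d(\tau)$. Thus, for a set of $a$ of measure at least $|\Omega|-C_1\tau$, where $C_1=C_1(d)$, we have both (4) and $B(a,n\rho)\subset\Omega'$. Integrating over these $a$ gives
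$$|G_\rho\cap\Omega'|\ge\theta(|\Omega|-C_1\tau).$$

Take a maximal disjoint family of closed $\rho$-balls centred in $G_\rho\cap\Omega'$. They lie in $\Omega$, and their doubles cover $G_\rho\cap\Omega'$. Removing them multiplies $(|\Omega|-C_1\tau)_+$ by at most $1-2^{-m}\theta$. It remains to take $\tau$ small and $J$ large. ∎

### Proof of Proposition 9

We may assume $\gamma>0$. Fix $\varepsilon<\min(\gamma,\varepsilon_0/3)$ and $\eta>0$. Since $\gamma(\varepsilon)\ge\gamma$, there are an affine map $T_*$ and an unbounded set $\Sigma\subset(0,\infty)$ such that
$$\log Z_\varepsilon(sT_*)\ge(\gamma-\varepsilon)[sT_*]\qquad(s\in\Sigma).$$

Translate the affine lattices $T^{-1}\mathbb Z^d$ and $\sigma T_*^{-1}\mathbb Z^d$ so that they contain $0$, and dilate them to covolume one. Call the results $\Lambda$ and $\Lambda_*$. Choose an open neighbourhood $O_1$ of the identity in $SL_d(\mathbb R)$ with compact closure in $O$. Put $\mathcal U=O_1\Lambda_*$. Note that $\mathcal U$ does not depend on $s$.

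Given $s$ and $t$, define $\rho=\rho(s,t)$ by
$$|\det(tT)|\,(\lambda\rho)^{d+1}=|\det(sT_*)| .$$
Thus $\rho$ is a constant times $(s/t)^{d/(d+1)}$, and $[sT_*]=(\lambda\rho)^m[tT]$. The two affine lattices
$$\Gamma=(tT\,\Pi_{a,\rho})^{-1}\mathbb Z^d,\qquad \Gamma_*=\sigma(sT_*)^{-1}\mathbb Z^d$$
have equal covolume. Up to translation and dilation, they are $g_\rho u_a\Lambda$ and $\Lambda_*$.

Suppose $g_\rho u_a\Lambda\in\mathcal U$. Then $\Gamma$ is a translate of $h_1\Gamma_*$ for some $h_1\in O_1$. The covering radius of $h_1\Gamma_*$ is $O(1/s)$, uniformly in $h_1$, so the translation can be chosen of length $O(1/s)$. Hence there is $s_0$, independent of $a$ and $t$, such that for $s\ge s_0$ we have $\Gamma=h\Gamma_*$ with $h\in O$.

This says that $tT\,\Pi_{a,\rho}h\sigma(sT_*)^{-1}$ is an affine automorphism of $\mathbb Z^d$. By (2), for $s\in\Sigma$ with $s\ge s_0$,
$$\log Z_\varepsilon(tT\,\Pi_{a,\rho}h\sigma)=\log Z_\varepsilon(sT_*)\ge(\gamma-\varepsilon)(\lambda\rho)^m[tT]. \tag{5}$$

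Take $J,R,\rho_0$ from Lemma 11. Fix $s_1>\dots>s_J\ge s_0$ in $\Sigma$ with $(s_j/s_{j+1})^{d/(d+1)}\ge R$. For every sufficiently large $t$, Lemma 11 applies to the radii $\rho_j=\rho(s_j,t)$. Lemma 10 and (5) then give
$$\log Z_{\varepsilon_0}(tT)\ge(\gamma-\varepsilon)\lambda^m(1-\eta)[tT].$$
Let $\varepsilon,\eta\to0$. ∎

## 6. Proof of Theorem 1 and Corollary 4

**Proposition 12.** *For a convex body $L$ and $\zeta>0$, let $\mathcal B=\{M\in\mathcal K:M\subset L,\ d_H(M,L)<\zeta\}$. Then*
$$\liminf t^{-\alpha}\log N_t(\mathcal B)\ge c\operatorname{as}(L).$$

*Proof.* Choose a finite set $F\subset\operatorname{int}L$ with $d_H(\operatorname{conv}F,L)<\zeta/2$. Apply Lemma 6 with $\eta<\operatorname{dist}(F,\partial L)$ and $\delta\le\varepsilon$. The cylinders $T_iY$ then miss $F$. Round the points of $tF$ to a set $F_t\subset\mathbb Z^d$. For large $t$, the set $F_t$ lies in $tL$ and misses every $tT_iY$.

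Put $M=T_i^{-1}L$, and consider an insulated element at $(x,y)$. Since $f_M(x)<y<3$, the point belongs to $M$. The convex function $f_M-\ell$ is negative at $x$. By (3) it is positive on the unit sphere, and hence positive outside $B$. Also $\ell<3$ on $B$. Therefore $M\setminus Y$ lies in the interior of the element's half-space.

Now choose a set $S_i$ counted by $Z_\varepsilon(tT_i\sigma)$ for each $i$, and put
$$P=\operatorname{conv}\Big(F_t\cup\bigcup_iS_i\Big).$$
By the previous paragraph, $P/t\in\mathcal B$ for large $t$, and the vertices of $P$ in $tT_iY$ are exactly the points of $S_i$. So different choices give different polytopes. By (G), sealed points keep their stars. Hence
$$N_t(\mathcal B)\ge e^{-b\#F}\prod_iZ_\varepsilon(tT_i\sigma).$$
Proposition 9 gives
$$\liminf t^{-\alpha}\log N_t(\mathcal B)\ge\gamma\lambda^m\sum_i[T_i]\ge c\lambda^m(\operatorname{as}(L)-\eta).$$
Let $\varepsilon,\eta\to0$. ∎

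*Proof of Theorem 1.* The upper bound in (a) follows from Proposition 8 and a finite cover. The lower bound follows from Proposition 12.

The set $\{L\in\mathcal K:L\subset K\}$ is compact. The upper bound for this set, together with Proposition 12 for some $L\in\mathcal M(K)$, gives $t^{-\alpha}\log\sum_{P\subset tK}w(P)\to cA(K)$.

To see that $c>0$, take $K$ to be the unit ball. By [6], $tK$ contains $n\ge t^\alpha/C$ lattice points in convex position. Their nonempty subsets give polytopes of total weight at least $(1+e^{-b})^n-1$. This proves (b).

Finally, the set
$$\mathcal A_\zeta=\{L\subset K:\operatorname{dist}(L,\mathcal M(K))\ge\zeta\}$$
is compact. By upper semicontinuity, $\sup_{\mathcal A_\zeta}\operatorname{as}<A(K)$. So (c) follows from (a) and (b). ∎

*Proof of Corollary 4.* Let $c_b$ and $N_t^b$ correspond to the constant weight $w\equiv e^b$. Let $v_t(\mathcal A)$ be the largest number of vertices of a lattice polytope $P$ with $P/t\in\mathcal A$. For $b>0$,
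$$b\,v_t(\mathcal A)\le\log N^b_t(\mathcal A)\le b\,v_t(\mathcal A)+\log N_t^0(\mathcal A).$$
For $\mathcal A=\{L\subset K\}$, all limit points of $t^{-\alpha}v_t(\mathcal A)$ therefore lie between $(c_b-c_0)A(K)/b$ and $c_bA(K)/b$. Letting $b\to\infty$ shows that $a_d=\lim c_b/b$ exists and that $t^{-\alpha}v_t(\mathcal A)\to a_dA(K)$. By [6], $a_d>0$.

The same inequality gives $\limsup t^{-\alpha}v_t(\mathcal A_\zeta)\le a_d\sup_{\mathcal A_\zeta}\operatorname{as}<a_dA(K)$. This proves the last assertion. ∎

## 7. Uniqueness in dimension three

In the plane, affine surface area is concave under Minkowski addition. In space we apply Minkowski addition to parallel plane sections instead. The resulting concavity is a global counterpart of Calabi's second variation inequality for affine maximal surfaces [13].

Use orthonormal coordinates $(x,y,z)$. Let the convex body $L$ have $z$-range $[a,a+\ell]$. For $s\in[0,1]$, let $L[s]\subset\mathbb R^2$ be its section at height $a+s\ell$, and let $h_L(\cdot,s)$ be the support function of this section. It is convex in the first variable, and concave and continuous in $s$. For $p\in\mathbb R$ put $v^\pm(p,s)=h_L((p,\pm1),s)$, and define
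$$I(L)=\sum_\pm\int_0^1\!\!\int_{\mathbb R}(-v^\pm_{ss})^{1/4}(v^\pm_{pp})^{3/4}\,dp\,ds .$$
The derivatives are pointwise second derivatives in one variable. They exist and are finite almost everywhere.

**Lemma 13.** $\operatorname{as}(L)=\ell^{1/2}I(L)$.

*Proof.* By affine covariance we may assume $a=0$ and $\ell=1$, so that $s=z$. Project $L$ to the $(x,z)$-plane. The part of $\partial L$ over the boundary of the projection lies on a convex cylinder. Two convex surfaces have equal curvature almost everywhere on their intersection, so this part has zero affine area. The rest of $\partial L$ consists of a lower and an upper graph.

For the lower graph $y=f(x,z)$, the function $v=v^-$ is the partial Legendre transform
$$v(p,z)=\sup_x\,(px-f(x,z)).$$
Suppose $f$ has a second-order expansion at $(x,z)$ with $f_{xx}>0$, and put $p=f_x(x,z)$. By convexity, a perturbation of $(p,z)$ of size $r$ moves the maximizing $x$ by $O(r)$. Maximizing the Taylor polynomial therefore gives
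$$v_{pp}=1/f_{xx},\qquad -v_{zz}=\det D^2f/f_{xx}.$$

For fixed $z$, the maps $x\mapsto f_x$ and $p\mapsto v_p$ are inverse monotone relations. The change of variables formula for monotone functions says that, for Borel $\Psi\ge0$,
$$\int_{\{0<v_{pp}<\infty\}}\Psi(p)\,dp=\int_{\{0<f_{xx}<\infty\}}\Psi(f_x)f_{xx}\,dx .$$
Also $\det D^2f=0$ wherever $f_{xx}=0$. Hence, for almost every $z$,
$$\int(-v_{zz})^{1/4}v_{pp}^{3/4}\,dp=\int(\det D^2f)^{1/4}\,dx .$$
Integrate in $z$, and treat the upper graph in the same way. ∎

Given convex bodies $L_0,L_1$, let $M$ be the convex body whose $z$-range is the average of their $z$-ranges and whose sections are
$$M[s]=\tfrac12\big(L_0[s]+L_1[s]\big).$$
Then $M\subset\frac12(L_0+L_1)$ and $h_M=\frac12(h_{L_0}+h_{L_1})$. The function $(\xi_1,\xi_2)\mapsto\xi_1^{1/4}\xi_2^{3/4}$ is concave on $[0,\infty)^2$, so Lemma 13 gives
$$\operatorname{as}(M)\ge\Big(\frac{\ell_0+\ell_1}2\Big)^{1/2}\,\frac{I(L_0)+I(L_1)}2\ge\Big(\frac{\ell_0+\ell_1}{2\sqrt{\ell_0\ell_1}}\Big)^{1/2}\sqrt{\operatorname{as}(L_0)\operatorname{as}(L_1)} . \tag{6}$$

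*Proof of Theorem 2.* Let $L_0,L_1\in\mathcal M(K)$. Since $M\subset K$, inequality (6) forces $\ell_0=\ell_1$ and $M\in\mathcal M(K)$. The $z$-direction was arbitrary. Therefore all members of $\mathcal M(K)$ have the same width in each direction.

In particular, $M$ and $\frac12(L_0+L_1)$ have the same widths. One contains the other, so they are equal. Comparing their sections gives
$$h_{L_0}(\xi,s+r)+h_{L_1}(\xi,s-r)\le h_{L_0}(\xi,s)+h_{L_1}(\xi,s)$$
for all $\xi\in\mathbb R^2$, all $s\in(0,1)$, and all small $r$ of either sign. So the $s$-derivatives of $h_{L_0}$ and $h_{L_1}$ agree wherever both exist. Hence $h_{L_1}(\xi,s)-h_{L_0}(\xi,s)$ does not depend on $s$.

Choose the $z$-direction so that each $L_i$ has a unique highest point; almost every direction will do. At $s=1$ the difference is then linear in $\xi$. It follows that $L_1=L_0+e$ for some vector $e$.

Suppose $e\ne0$. The body $L_0+[0,e]$ lies in $K$. Taking $e$ as the vertical direction, its boundary contains the lower graph of $L_0$ and a translate of the upper graph. So it also belongs to $\mathcal M(K)$. But it is wider than $L_0$ in the direction $e$, a contradiction.

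Thus $L_0=L_1$. The limit shape statement follows from Theorem 1(c). ∎

## 8. Bodies that are their own limit shape

Let $K$ be smooth with positive Gauss curvature. Let $\omega_K$ be its affine area measure, and let $\nu=\kappa^{-1/(d+1)}n$ be its affine conormal, where $n$ is the outer unit normal.

At each $u\in\partial K$ there are *affine normal coordinates*. These are volume-preserving affine coordinates in which $u=0$, the lower function of $K$ is $f(x)=q(x)+O(|x|^3)$, and $W=(\det D^2f)^{-1/(d+1)}$ satisfies $\nabla W(0)=0$. In these coordinates,
$$\nu=W\,(\nabla f,-1),\qquad \sum_if_{iik}(0)=0,\qquad H(u)=-\Delta W(0)/m .$$
With this sign convention, $H=1$ on the unit sphere.

Theorem 3 rests on the following inequality of Heintze–Karcher type.

**Proposition 14.** *Suppose $H\ge0$. For a convex body $M\subset K$, put $\delta_M(u)=\min_{v\in M}\langle\nu(u),u-v\rangle$. Then*
$$\operatorname{as}(M)\le\int_{\partial K}\Big(1-\frac d{d+1}H\,\delta_M\Big)_+^m\,d\omega_K . \tag{7}$$

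*Proof.* *Reduction to the smooth case.* The quantity $\operatorname{as}(M)$ is the integral over the unit sphere of the product of the principal radii of curvature, raised to the power $d/(d+1)$ [16]. Smooth the support function of $M$ by averaging over small rotations, and add a small ball. The Hessians of the support functions converge almost everywhere. By Fatou's lemma, these approximations $M_k$ satisfy $\liminf\operatorname{as}(M_k)\ge\operatorname{as}(M)$. The right side of (7) is continuous in $M$. After a slight shrinking, we may therefore assume that $M$ is smooth, has positive curvature, and lies in $\operatorname{int}K$.

*A correspondence between the boundaries.* For $v\in\partial M$ with outer normal $n_v$, consider
$$\Phi_v(u)=d\log\langle\nu(u),u-v\rangle-\log\langle n_v,u-v\rangle$$
on the cap $\{u\in\partial K:\langle n_v,u-v\rangle>0\}$. This function tends to $+\infty$ at the boundary of the cap, so it attains its minimum. Call $(u,v)$ a *pair* if $u$ is a minimizer. The set of pairs is compact.

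Fix a pair, and use affine normal coordinates at $u$. Write points of the open upper half-space as $(V,1)/\tau$ with $\tau>0$. In the projective coordinates $(V,\tau)$, the body $M$ becomes a smooth convex body $M'$ of positive curvature.

Since $\langle n_v,u-v\rangle>0$, the supporting half-space of $M$ at $v$ has the form $\{1+\xi\cdot x-ky\le0\}$. In the new coordinates it is $\{\tau'\le k-\xi\cdot V'\}$. So near $v=(V,1)/\tau$, the boundary of $M'$ is a graph $\tau=-F(V)$, with
$$D^2F>0,\qquad \xi=\nabla F(V),\qquad k=\tau+\xi\cdot V .$$

As a function of the point $(x,f(x))$, and up to an additive constant,
$$\Phi_v=d\log W+d\log\big(1-V\cdot\nabla f+\tau(x\cdot\nabla f-f)\big)-\log(1+\xi\cdot x-kf).$$
At $x=0$ we obtain
$$\nabla\Phi_v=-d\,V-\xi,\qquad D^2\Phi_v=d\big(D^2W-D^3f[V]+\tau I-V\otimes V\big)+kI+\xi\otimes\xi .$$
At a pair, $\xi=-d\,V$, so $k=\tau-d|V|^2$. The terms in $|V|^2$ then cancel in the trace, because $d^2-d-md=0$. Thus
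$$D^2\Phi_v\ge0,\qquad \operatorname{tr}D^2\Phi_v=m\big((d+1)\tau-d\,H(u)\big). \tag{8}$$

The relation $\xi=-d\,V$ also shows that $(V,\tau)$ is the unique maximizer of $\tau'-\frac d2|V'|^2$ on $M'$. Hence each $u$ belongs to at most one pair.

*The Jacobian.* Near a pair, the implicit function theorem solves $\nabla\Phi_v=0$ for $v$ as a smooth function of $u$. At the pair,
$$\frac{\partial V}{\partial x}=(d\,I+D^2F)^{-1}D^2\Phi_v .$$

The density of $\omega_K$ in the variable $x$ is $1$ at $x=0$. Differentiating $\tau v=(V,1)$ twice with respect to $V$ gives
$$\det(\partial_1v,\dots,\partial_mv,\partial_{ij}v)=\tau^{-(d+1)}F_{ij}.$$
So the density of $\omega_M$ in the variable $V$ is $\tau^{-m}(\det D^2F)^{1/(d+1)}$.

Apply $d+r\ge(d+1)r^{1/(d+1)}$ to the eigenvalues $r$ of $D^2F$, and then use (8) with the arithmetic–geometric mean inequality. The Jacobian of $u\mapsto v$ with respect to the two affine area measures is
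$$\frac{(\det D^2F)^{1/(d+1)}\det D^2\Phi_v}{\tau^m\det(d\,I+D^2F)}\le\det\frac{D^2\Phi_v}{(d+1)\tau}\le\Big(1-\frac{d\,H(u)}{(d+1)\tau}\Big)^m .$$
The last bracket is nonnegative by (8). Since $1/\tau=\langle\nu(u),u-v\rangle\ge\delta_M(u)$, the Jacobian is at most the integrand in (7).

Partition the set of pairs into finitely many Borel pieces, each lying in the graph of one of these local maps. Every $v$ occurs in a pair, and every $u$ occurs at most once. The area formula now gives (7). ∎

*Proof of Theorem 3.* If $H\ge0$, then (7) gives $\operatorname{as}(M)\le\operatorname{as}(K)$ for all convex bodies $M\subset K$. If $M\ne K$, then $\delta_M>0$ on a nonempty open set, so the inequality is strict when $H>0$. The limit shape statement follows from Theorem 1(c).

Conversely, suppose $H(u)<0$. In affine normal coordinates at $u$, replace $f$ by $f+r\psi$, where $\psi\ge0$ is smooth, nonzero and supported near $0$. For small $r>0$ this gives a convex subset of $K$. The cofactor matrix of $D^2f$ is divergence free, so the derivative of the affine area at $r=0$ is
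$$\frac1{d+1}\int\psi\sum_{i,j}(\operatorname{cof}D^2f)_{ij}\,\partial_{ij}(W^d)\,dx .$$
At $0$ the sum equals $-d\,m\,H(u)>0$. So the derivative is positive when the support of $\psi$ is small, and $K\notin\mathcal M(K)$. ∎
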